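\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}
\usepackage{framed}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newenvironment{proofof}[1]{\par\medskip{\noindent \bf Proof of #1:}}{\qed\par\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{theorem*}{Theorem}

\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\E}{\operatorname{\mathbf{E}}}
\renewcommand{\Pr}{\operatorname{\mathbf{Pr}}}
\newcommand{\inp}[2]{\langle #1, #2\rangle}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\polylog}{\mathsf{polylog}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\sgn}{\mathsf{sign}}

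\title{Is your polytope a short sum of low-dimensional functions?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A linear junta is a function on $\R^n$ that depends on only a few linear forms. We prove that, under the Gaussian measure, every intersection of $k$ halfspaces is $\eps$-close to a sum of $2^{\polylog(k/\eps)}$ linear juntas, each of dimension $\polylog(k/\eps)$. It is therefore also $\eps$-close to a network with one hidden layer whose size and weights are $2^{\polylog(k/\eps)}$. This is a counterpart for polytopes of the Fourier concentration of CNF formulas.

As a consequence, intersections of $k$ halfspaces can be agnostically learned with non-adaptive queries in time $\poly(n)\cdot 2^{\polylog(k/\eps)}$. The best previous bound, $\poly(n)\cdot 2^{\poly((\log k)/\eps)}$, is exponential in $1/\eps$. For constant $\eps$ our algorithm runs in time $\poly(n)\cdot k^{O(\log\log k)}$. In quasi-polynomial time it also agnostically learns linear decision trees and nearest neighbor classifiers, and it learns unions of polytopes. The main new ingredient is that a polytope with $k$ facets and measure $p$ is noise stable \emph{relative to its own measure}, at noise rate $1/\polylog(k/p)$, once $O(\log(1/p))$ directions are shielded from the noise.
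\end{abstract}

\section{Introduction}

A function $f:\R^n\to\R$ is a \emph{linear $k$-junta} if $f(x)$ is determined by the projection of $x$ to a subspace of dimension at most $k$. De, Mossel and Neeman~\cite{DMN19} showed that Boolean linear juntas of bounded Gaussian surface area can be tested with a number of queries that does not depend on $n$. Their motivation was \emph{model compression}: one has black-box access to a complicated classifier and wants to know whether a simple one would do as well. Their main example of a simple classifier is an intersection of $k$ halfspaces, a class which they test with $(k/\eps)^{O(k)}$ queries. Since a real classifier will at best be correlated with a simple one, they later gave a noise-tolerant tester, which makes $k^{\poly((\log k)/\eps)}$ queries~\cite{DMN21}. Both testers search through a net of functions, and neither is meant to be fast.

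To compress a model, one must go on to produce the replacement in a reasonable amount of time. This task is known as \emph{agnostic learning with queries}. Write $\dist(f,g)=\Pr[f(x)\neq g(x)]$, where $x$ is a standard Gaussian vector. An algorithm agnostically learns a class $\mathcal C$ if, given oracle access to an arbitrary $f:\R^n\to\{-1,1\}$, with probability at least $0.9$ it outputs an explicit hypothesis $\hat f$ with
\[
\dist(f,\hat f)\le \inf_{g\in\mathcal C}\dist(f,g)+\eps .
\]
The hypothesis need not lie in $\mathcal C$. We call an intersection of at most $k$ halfspaces a \emph{$k$-facet polytope}; it may be unbounded. Besides polytopes themselves, we consider the following classifiers built from them.
\begin{itemize}
\item \emph{Polyhedral classifiers of size $k$}: functions that are constant on each cell of a partition of $\R^n$ into at most $k$ polytopes with $k$ facets each. Examples are decision trees with $k$ leaves and a halfspace at every node (linear decision trees), and nearest neighbor rules with $k$ labeled sites.
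\item \emph{Unions} of $k$ possibly overlapping polytopes with $k$ facets each, and \emph{majority votes} of $k$ linear decision trees with $k$ leaves each.
\end{itemize}
The fastest known agnostic learner for a single polytope is due to Diakonikolas, Kane, Kontonis, Tzamos and Zarifis~\cite{DKKTZ24} and takes time $\poly(n)\cdot 2^{\poly((\log k)/\eps)}$. The classes in the list can have surface area of order $k$, and the bounds that we know of for them are exponential in a power of $k$, even for constant $\eps$.

\begin{question}\label{q:learn}
Can polytopes and polyhedral classifiers be agnostically learned in time that is polynomial in $n$ and quasi-polynomial in both $k$ and $1/\eps$?
\end{question}

The algorithms above locate one relevant subspace and treat the target as a generic noise stable function on it. In effect, they approximate it by a polynomial. This cannot answer Question~\ref{q:learn}, since even one halfspace needs degree $\Omega(1/\eps^2)$~\cite{DKPZ21}. On the Boolean cube the situation is better. By the theorems of Linial, Mansour and Nisan~\cite{LMN93} and Mansour~\cite{Man95}, a CNF with $k$ clauses is $\eps$-close to a sum of quasi-polynomially many juntas on $\polylog(k/\eps)$ variables. This suggests using many small subspaces in place of one large one.

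\begin{question}\label{q:structure}
Is every $k$-facet polytope $\eps$-close to a short sum of linear juntas of dimension $\polylog(k/\eps)$?
\end{question}

We answer both questions positively. A \emph{cosine sum of size $M$} is a function $\sum_{j\le M}c_j\cos(\inp{\xi_j}{x}+\phi_j)$ whose \emph{weight} $\sum_j|c_j|$ and frequencies $|\xi_j|$ are all at most $M$. It is a network with a single hidden layer.

\begin{theorem*}
The indicator of a $k$-facet polytope is within $\eps$, in Gaussian $L_1$ distance, of a sum of $2^{\polylog(k/\eps)}$ linear juntas, each of dimension $\polylog(k/\eps)$ and of $L_2$ norm at most $1$. It is also within $\eps$ of a cosine sum of size $2^{\polylog(k/\eps)}$.
\end{theorem*}

The proof is in Section~\ref{sec:structure}. Nothing is assumed about the angles between the facets or about their distances from the origin. Our exponent is $O(\log^{17}(k/\eps))$, and we have not tried to optimize the power $17$. It cannot be brought below $2$, as Section~\ref{sec:lb} shows.

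\begin{theorem*}
There is a $k$-facet polytope such that every cosine sum within $1/k$ of its indicator has weight $k^{\Omega(\log k)}$.
\end{theorem*}

\subsubsection*{Agnostic learning of polytopes}
With queries, one can compete with the best cosine sum of size $M$ in time $\poly(n,M)$. Combining this with the structure theorem gives our main algorithmic result.

\begin{theorem*}
Intersections of $k$ halfspaces can be agnostically learned under the Gaussian measure, with non-adaptive queries, in time $\poly(n)\cdot 2^{\polylog(k/\eps)}$. For every constant $\eps>0$ the running time is $\poly(n)\cdot k^{O(\log\log k)}$.
\end{theorem*}

Thus the dependence on $1/\eps$ drops from exponential to quasi-polynomial, and for constant $\eps$ the dependence on $k$ drops from quasi-polynomial to almost polynomial. Queries appear to be essential. From random examples, statistical query algorithms need time $n^{\Omega(1/\eps^2)}$ already for $k=1$~\cite{DKPZ21}.

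\subsubsection*{Trees, nearest neighbors and unions}
Because an error of $\eps/k$ costs little more than an error of $\eps$, we can add up the approximations of many polytopes.

\begin{theorem*}
Polyhedral classifiers of size $k$ can be agnostically learned under the Gaussian measure, with non-adaptive queries, in time $\poly(n)\cdot 2^{\polylog(k/\eps)}$. If $f$ is a union of $k$ polytopes with $k$ facets, or a majority vote of $k$ linear decision trees with $k$ leaves, then $f$ can be learned to error $\eps$ in the same time.
\end{theorem*}

The last two theorems are proved in Section~\ref{sec:learn}. Our learner is improper, so it does not by itself give a tester for these classes. Unlike a tester, it must pay for the dimension, since a hypothesis close to an unknown halfspace carries $\Omega(n)$ bits of information.

\subsection{Related Work}

\paragraph{Linear juntas and surface area.}
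Klivans, O'Donnell and Servedio~\cite{KOS08} showed that sets of Gaussian surface area $s$ are agnostically learnable in time $n^{O(s^2/\eps^4)}$; see~\cite{PSW26} for a nearly optimal exponent. Nazarov's bound $s=O(\sqrt{\log k})$ for $k$-facet polytopes is the reason for the dependence on $k$ there and in~\cite{DMN21,DKKTZ24}. The papers~\cite{DMN19,DMN21,DKKTZ24} remove $n$ from the exponent by using gradients of a smoothed version of $f$ to find the relevant subspace. Vempala~\cite{Vem10} found that subspace from the covariance of the positive examples, and the same covariance appears in our analysis.

\paragraph{CNF and DNF formulas.}
Gopalan, Kalai and Klivans~\cite{GKK08} turned Mansour's theorem into an agnostic query learner for DNFs. Gheorghiu~\cite{Ghe26} recently obtained polynomial time for constant error. These results rest on the fact that a random restriction leaves a narrow formula depending on few coordinates. That argument does not apply to halfspaces in general position.

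\paragraph{Learning with queries.}
Gopalan, Klivans and Meka~\cite{GKM12} learn arbitrary functions of $k$ halfspaces by working through prefixes of the input, in time exponential in $k$. Our algorithm also works prefix by prefix, as does that of Kushilevitz and Mansour~\cite{KM93}. Its inner routine is a sampled form of the tensor-train SVD~\cite{Ose11}; a similar sweep is used for the improper learning of quantum product states in~\cite{BBK25}. Its outer loop is distribution-specific agnostic boosting~\cite{KK09,Fel10}. We include full proofs of both, but the main contribution of this paper is the structure theorem.

\subsection{Techniques}
Let $K$ be a polytope and let $x'$ be a noisy copy of $x$, generated from $x$ and a fresh Gaussian vector $z$. Then
\[
\one_K(x)=\E_z\one_K(x')+\E_z\big[\one_{\{x\in K,\ x'\notin K\}}-\one_{\{x'\in K,\ x\notin K\}}\big].
\]
The first term is smooth. The second is usually treated as the error, which forces the noise rate to be polynomially small in $\eps$. We keep the second term. If it is split according to the first violated facet, it becomes a signed sum of $2k$ \emph{polytopes} in the variables $(x,z)$, so we can expand it again in the same way. If each round halves the total measure of the polytopes that remain, then $\log(1/\eps)$ rounds suffice.

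The polytopes met along the way have very small measure, so Nazarov's bound says nothing useful about them. We need the noise to move only a small \emph{fraction} of $K$ outside $K$. This is false for a thin slab. However, a convex set of measure $e^{-m}$ is thin in only $O(m)$ directions, and we apply no noise in those. The smooth term is then an arbitrary function of the thin directions and essentially a low-degree polynomial in the others, which makes it a short sum of linear juntas.

It remains to show that thin directions are the only obstruction (Lemma~\ref{lem:stable}). This is a Gaussian relative of the satisfiability coding lemma of Paturi, Pudl\'ak and Zane~\cite{PPZ97}. We prove that shrinking $K$ slightly towards its centroid loses little of its measure, so that most points of $K$ are far from every facet. For this we study the mean squared distance from a Gaussian point to $K$. Its rate of growth under dilation is governed by the expected codimension of the nearest face. There are at most $k^j$ faces of codimension $j$, and a union bound shows that the expected codimension is at most $O(\log k)$ times the mean squared distance, up to an additive constant. The result is a differential inequality with rate $O(\log k)$.

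\section{Preliminaries}

We write $\gamma$ for the standard Gaussian measure in any dimension. Expectations, norms $\|\cdot\|_p$ and inner products of functions refer to $\gamma$, and we ignore null sets. The Euclidean norm is $|\cdot|$ and the closed unit ball is $\B$. The letters $c,C$ denote positive absolute constants. Running times count operations on real numbers, and we regard the diagonalization of a symmetric matrix as a polynomial-time operation. For $k\ge 3$ and $0<\eps\le 1/2$ put
\[
\kappa(k,\eps)=\min\Big\{\ln^{17}\frac k\eps,\ \ \frac{\ln k}{\eps^4}\cdot\ln\frac{\ln k}{\eps}\Big\}.
\]

\begin{definition}
A \emph{$(J,W)$-sum} is a finite sum $\sum_j g_j$ of linear $J$-juntas with $\sum_j\|g_j\|_2\le W$.
\end{definition}

\begin{fact}\label{fact:average}
If $g(x,z)$ is a linear $J$-junta, then $\E_z g(x,z)$ is a linear $J$-junta in $x$, and its $L_2$ norm is at most $\|g\|_2$.
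\end{fact}
Indeed, if $g(x,z)=u(Ax+A'z)$ where $A,A'$ have $J$ rows, then the average depends only on $Ax$.

\subsection{Hermite expansion and noise}
Let $(h_\alpha)$ be the orthonormal Hermite polynomials, and let $f^{=d}$, $f^{\le d}$ and $f^{>d}$ be the parts of $f$ of the indicated degrees. The Ornstein--Uhlenbeck operator $P_tf(x)=\E_z f(e^{-t}x+\sqrt{1-e^{-2t}}z)$ multiplies $h_\alpha$ by $e^{-t|\alpha|}$ and is a contraction on $L_1$.

\begin{fact}[Nazarov, see \cite{KOS08,CCK17}; Ledoux \cite{Led94}]\label{fact:nazarov}
Let $w_1,\dots,w_k$ be unit vectors, $\Phi(x)=\max_i(\inp{w_i}{x}-\theta_i)$, $K=\{\Phi\le0\}$ and $s=\sqrt{2\ln k}+2$. Then $\Pr[|\Phi(x)|\le u]\le 2su$ for all $u>0$, and $\|\one_K-P_t\one_K\|_1\le Cs\sqrt t$ for all $t>0$.
\end{fact}

\subsection{Some inequalities for convex sets}

\begin{fact}[Pr\'ekopa \cite{Pre73}]\label{fact:prekopa}
For convex sets $A,A'$ and $\alpha\in[0,1]$ we have $\gamma((1-\alpha)A+\alpha A')\ge\gamma(A)^{1-\alpha}\gamma(A')^\alpha$. Marginals of a log-concave density are log-concave.
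\end{fact}

\begin{fact}[\cite{KPB61}]\label{fact:cv}
A non-negative random variable $Y$ with a log-concave density satisfies $\mathsf{Var}[Y]\le(\E Y)^2$.
\end{fact}

\begin{fact}[Talagrand \cite{Tal96}]\label{fact:talagrand}
If $\gamma(K)\ge e^{-m}$, then the mean squared distance from a Gaussian point to $K$ is at most $2m$.
\end{fact}

\subsection{Projection onto a polytope}\label{sec:proj}
Let $K=\{x:\inp{w_i}{x}\le\theta_i\text{ for }i\le k\}$ be non-empty. Let $\pi(y)$ be the point of $K$ nearest to $y$, and put $v(y)=y-\pi(y)$. As for any closed convex set, $v$ is $1$-Lipschitz, $\nabla|v|^2=2v$, and
\begin{equation}\label{eq:proj}
\inp{v(y)}{\pi(y)-a}\ge0\quad(a\in K),\qquad \pi\big(\pi(y)+\delta v(y)\big)=\pi(y)\quad(\delta\ge0).
\end{equation}
The space is divided into finitely many convex pieces, according to the face whose relative interior contains $\pi(y)$. On each piece, $\pi$ is the orthogonal projection onto the affine hull of that face, which is an intersection of some of the hyperplanes $\inp{w_i}{x}=\theta_i$. Hence, for almost every $y$, the Jacobian matrix of $v$ is the orthogonal projection onto a subspace $S(y)$ which is spanned by some of the $w_i$ and contains $v(y)$. We write
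\[
d(y)=\dim S(y),\qquad F_K(\rho)=\E|v(\rho x)|^2 .
\]

\section{Decomposing a polytope into linear juntas}\label{sec:structure}

This section is devoted to the structure theorem.

\begin{theorem}\label{thm:structure}
Let $K\subseteq\R^n$ be a $k$-facet polytope, where $k\ge3$. Let $0<\eps\le1/2$ and $\ell=\ln(k/\eps)$.
\begin{enumerate}
\item There are $e^{O(\ell^{17})}$ linear $O(\ell^{16})$-juntas $g_j$ with $\|g_j\|_2\le1$ and $\|\one_K-\sum_jg_j\|_1\le\eps$.
\item There is a cosine sum $g$ of size $e^{O(\kappa(k,\eps))}$ with $\|\one_K-g\|_1\le\eps$.
\end{enumerate}
\end{theorem}

We first state the key lemma and deduce the theorem from it. Put
\[
L=L(k)=4\ln(3k)+3 .
\]
Given a subspace $V$, let $\Pi$ be the orthogonal projection onto $V^\perp$. For independent Gaussian vectors $x,z$ and $t>0$ define
\begin{equation}\label{eq:noise}
x'=(x-\Pi x)+e^{-t}\,\Pi x+\sqrt{1-e^{-2t}}\,\Pi z .
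\end{equation}
Thus $x'$ is a standard Gaussian vector which agrees with $x$ on $V$.

\begin{lemma}[Relative noise stability]\label{lem:stable}
Let $K$ be a $k$-facet polytope with $\gamma(K)\ge e^{-m}$, where $m\ge L$. There is a subspace $V$ of dimension at most $4m$ such that, for $t=c/(L^4m^5)$,
\[
\Pr[x\in K,\ x'\notin K]\le\gamma(K)/4 .
\]
\end{lemma}

It yields one round of the expansion.

\begin{lemma}\label{lem:step}
Let $K\subseteq\R^N$ be any $k$-facet polytope and let $m\ge L$. For some integer $D=O(L^4m^6)$ there are
\begin{enumerate}
\item a sum $g$ of at most $(k+1)^D$ linear $(4m+D)$-juntas, each of $L_2$ norm at most $1$, and
\item at most $2k$ polytopes $K_i\subseteq\R^{2N}$ with $2k$ facets each and $\sum_i\gamma(K_i)\le\gamma(K)/2$, together with signs $\sigma_i$,
\end{enumerate}
such that $\big\|\one_K-g-\sum_i\sigma_i\E_z\one_{K_i}(\cdot,z)\big\|_1\le e^{-m}$.
\end{lemma}

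\begin{proof}
If $\gamma(K)<e^{-m}$, take $g=0$ and no polytopes. Otherwise take $V$ and $t$ from Lemma~\ref{lem:stable}. Write $K=H_1\cap\dots\cap H_k$, where $H_i$ has normal $w_i$, and let
\begin{align*}
A_i&=\{(x,z):x\in K,\ x'\in H_1\cap\dots\cap H_{i-1},\ x'\notin H_i\},\\
A_i'&=\{(x,z):x'\in K,\ x\in H_1\cap\dots\cap H_{i-1},\ x\notin H_i\}.
\end{align*}
Since $x'$ is linear in $(x,z)$, these are $2k$-facet polytopes. The $A_i$ partition the event $\{x\in K,x'\notin K\}$, and the $A_i'$ partition $\{x'\in K,x\notin K\}$. These two events have equal probability, because $x$ and $x'$ have the same law. So the $2k$ polytopes have total measure at most $\gamma(K)/2$, and
\[
\one_K(x)=\E_z\one_K(x')+\sum_i\E_z\big[\one_{A_i}(x,z)-\one_{A_i'}(x,z)\big].
\]

It remains to approximate the first term. Let $x_V=x-\Pi x$, and let $y$ list the coordinates of $x$ in an orthonormal basis of the span of $\Pi w_1,\dots,\Pi w_k$. Then $y$ has at most $k$ entries, and $\one_K$ depends only on $(x_V,y)$. Expanding in $y$ gives $\one_K=\sum_\alpha c_\alpha(x_V)h_\alpha(y)$ with $\sum_\alpha\|c_\alpha\|_2^2\le1$, and so
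\[
\E_z\one_K(x')=\sum_\alpha e^{-t|\alpha|}c_\alpha(x_V)h_\alpha(y).
\]
Let $g$ consist of the terms with $|\alpha|\le D=\lceil m/t\rceil$. There are at most $(k+1)^D$ of them. Each depends only on $x_V$ and at most $D$ entries of $y$. The remaining terms have total $L_2$ norm at most $e^{-tD}\le e^{-m}$.
\end{proof}

\begin{proofof}{Theorem~\ref{thm:structure}}
Put
\[
r=\lceil\log_2(2/\eps)\rceil,\qquad k_*=2^rk,\qquad m=\max\{L(k_*),\ \ln(2k_*^r/\eps)\}.
\]
Apply Lemma~\ref{lem:step} with this $m$ to $K$, then to each of the polytopes it produces, and so on for $r$ rounds. This builds a tree. A node at depth $j$ is a $2^jk$-facet polytope in $\R^{2^jn}$, and the nodes at depth $j$ have total measure at most $2^{-j}$. A node at depth less than $r$ has at most $k_*$ children, so there are at most $k_*^r$ such nodes.

Substitute each expansion into that of its parent, and average over all variables other than the original $x$. Averaging does not increase $L_1$ norms. Hence the errors from Lemma~\ref{lem:step} add up to at most $k_*^re^{-m}\le\eps/2$, and discarding the nodes at depth $r$ costs at most $2^{-r}\le\eps/2$. By Fact~\ref{fact:average}, what remains is a sum of at most $k_*^r(k_*+1)^D$ linear $(4m+D)$-juntas of norm at most $1$, where $D=O(L(k_*)^4m^6)$. Since $L(k_*)=O(\ell)$ and $m=O(\ell^2)$, we have $D=O(\ell^{16})$. This proves the first item.

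For the second item we use two results from the appendix. The first item and Proposition~\ref{prop:constant} each give a $(J,W)$-sum within $\eps/5$ of $\one_K$. Lemma~\ref{lem:cosine} turns such a sum into a cosine sum within $\eps$ of $\one_K$, the logarithm of whose size is $O\big(\ln(W/\eps)+J\ln((\ln k)/\eps)\big)$. The two choices give the two expressions in the definition of $\kappa$.
\end{proofof}

\subsection{Relative noise stability of polytopes}

The proof of Lemma~\ref{lem:stable} takes four steps. The first identifies the thin directions.

\begin{lemma}\label{lem:shape}
Let $K$ be a closed convex set with $\gamma(K)\ge e^{-m}$, where $m\ge1$. Let $a$ and $\Sigma$ be the mean and covariance of $\gamma$ conditioned on $K$. Let $V$ be spanned by the eigenvectors of $\Sigma$ with eigenvalue less than $1/4$, and let $\Pi$ project onto $V^\perp$. Then:
\begin{enumerate}
\item $|a|^2\le2m$ and $\dim V\le4m$;
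\item every halfspace $\{x:\inp wx\le\theta\}$ containing $K$ satisfies $\theta-\inp wa\ge|\Pi w|/2$;
\item $a+e^{-2m}\B\subseteq K$.
\end{enumerate}
\end{lemma}

\begin{proof}
The conditioned measure has relative entropy $\ln(1/\gamma(K))\le m$ with respect to $\gamma$. Among measures with mean $a$ and covariance $\Sigma$, the Gaussian one has the least relative entropy. So the eigenvalues $\mu_i$ of $\Sigma$ satisfy
\[
|a|^2+\sum_i(\mu_i-1-\ln\mu_i)\le2m .
\]
Every summand is non-negative, and it exceeds $1/2$ when $\mu_i<1/4$. This gives the first item. It also gives $\mu_i\ge e^{-2m-1}\ge e^{-4m}$ for all $i$.

Conditioned on $K$, the variable $\theta-\inp wx$ is non-negative and has a log-concave density. By Fact~\ref{fact:cv},
\[
\theta-\inp wa\ge\sqrt{w^T\Sigma w}\ge\max\{|\Pi w|/2,\ e^{-2m}|w|\}.
\]
This proves the second item. The third follows because $K$ is the intersection of the halfspaces containing it.
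\end{proof}

The second step is where the number of facets matters most. We use the notation of Section~\ref{sec:proj}. The identity (\ref{eq:stein}) below is familiar from constrained regression~\cite{MW00}.

\begin{lemma}\label{lem:faces}
For a non-empty $k$-facet polytope $K$ and $\rho\ge1$,
\[
\E\, d(\rho x)\le\max\{1,\ LF_K(\rho)/\rho^2\}.
\]
Moreover $F_K(1+1/L)+1\le e^2(F_K(1)+1)$.
\end{lemma}

\begin{proof}
Write $\bar d=\E\, d(\rho x)$ and $F=F_K$. The divergence of $x\mapsto v(\rho x)$ is $\rho\, d(\rho x)$, so Gaussian integration by parts gives
\begin{equation}\label{eq:stein}
\E\inp{v(\rho x)}{x}=\rho\,\bar d .
\end{equation}
Let $S$ range over the subspaces spanned by subsets of the normals, let $x_S$ be the projection of $x$ to $S$, and put
\[
Y=\max_S\big(|x_S|^2-4\ln(3k)\dim S\big).
\]
At most $k^j$ of these subspaces have dimension $j$, and for each of them $\E e^{|x_S|^2/4}=2^{j/2}$. Therefore $\E e^{Y/4}\le\sum_{j\ge0}(\sqrt2/3)^j\le2$, and Jensen's inequality gives $\E Y\le3$. Since $v(\rho x)\in S(\rho x)$, applying Cauchy--Schwarz to (\ref{eq:stein}) yields
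\[
\rho^2\bar d^{\,2}\le F(\rho)\cdot\E|x_{S(\rho x)}|^2\le F(\rho)\big(4\ln(3k)\,\bar d+3\big).
\]
If $\bar d\ge1$, the right side is at most $F(\rho)L\bar d$. This proves the first claim.

For the second, $F'(\rho)=2\E\inp{v(\rho x)}{x}=2\rho\bar d$. For $1\le\rho\le2$ this is at most $4+2LF(\rho)\le2L(F(\rho)+1)$. Now integrate the derivative of $\ln(F+1)$ from $1$ to $1+1/L$.
\end{proof}

A polytope can be close to a typical Gaussian point and still have measure zero. The third step shows that a small neighborhood of it has substantial measure.

\begin{lemma}\label{lem:nbhd}
Let $K$ be a $k$-facet polytope and $R\ge1$. Suppose that $F_K(1)\le R^2$ and that $K$ contains a point $a$ with $|a|\le R$. Then for $0<\delta<1$,
\[
\gamma(K+2R\delta\,\B)\ge\tfrac12\,e^{-4R^2}\delta^{4LR^2}.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:faces}, $\E\, d(x)\le LR^2$. By Markov's inequality, the set
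\[
G=\{y:|v(y)|\le2R,\ d(y)\le4LR^2\}
\]
has measure at least $1/2$. Consider the piecewise affine map
\[
T(y)=\pi(y)+\delta v(y)=y-(1-\delta)v(y).
\]
By (\ref{eq:proj}), $T(y)$ determines $\pi(y)$ and hence $v(y)$, so $T$ is injective. Its Jacobian determinant is $\delta^{d(y)}$, and $T(G)\subseteq K+2R\delta\,\B$. Again by (\ref{eq:proj}), $\inp{v(y)}{y}\ge\inp{v(y)}{a}$, which is at least $-2R^2$ on $G$. Hence $|T(y)|^2\le|y|^2+8R^2$ on $G$. A change of variables gives
\[
\gamma(T(G))=\int_G\delta^{d(y)}e^{(|y|^2-|T(y)|^2)/2}\,d\gamma(y)\ge\tfrac12\,\delta^{4LR^2}e^{-4R^2}.\qedhere
\]
\end{proof}

The fourth step combines the first three. With $a$ as in Lemma~\ref{lem:shape}, let $K[\lambda]=\lambda a+(1-\lambda)K$ be the result of shrinking $K$ towards $a$. These sets contain $a$ and decrease as $\lambda$ grows.

\begin{lemma}\label{lem:shrink}
Let $K$ be a $k$-facet polytope with $\gamma(K)\ge e^{-m}$, where $m\ge L$. Then $\gamma(K[\lambda])\ge\frac78\gamma(K)$ for $\lambda=c/(Lm)^2$.
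\end{lemma}

\begin{proof}
Let $\rho=1+1/L$ and $\lambda_1=1/(L+1)$, so that $K[\lambda_1]=\lambda_1a+K/\rho$. The distance from $x$ to $K[\lambda_1]$ is at most $|a|$ plus the distance from $\rho x$ to $K$. By Fact~\ref{fact:talagrand} and Lemmas~\ref{lem:shape} and~\ref{lem:faces},
\[
F_{K[\lambda_1]}(1)\le2|a|^2+2F_K(\rho)\le4m+2e^2(2m+1)\le50m .
\]
Apply Lemma~\ref{lem:nbhd} to $K[\lambda_1]$ with $R=\sqrt{50m}$ and $\delta=\lambda_1e^{-2m}/(4R)$. By convexity and the third item of Lemma~\ref{lem:shape},
\[
K[\lambda_1]+2R\delta\,\B\subseteq K[\lambda_1]+\tfrac{\lambda_1}{2}(K-a)=K[\lambda_1/2].
\]
As $\ln(1/\delta)=O(m)$, we get $\gamma(K[\lambda_1/2])\ge e^{-CLm^2}$ for a constant $C\ge 1$.

This is a weak bound, but log-concavity improves it at smaller scales. For $\alpha\in[0,1]$ we have $K[\alpha\lambda_1/2]=(1-\alpha)K+\alpha K[\lambda_1/2]$. Fact~\ref{fact:prekopa} therefore gives
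\[
\gamma(K[\alpha\lambda_1/2])\ge\gamma(K)\,e^{-\alpha CLm^2}.
\]
Take $\alpha=1/(8CLm^2)$.
\end{proof}

\begin{proofof}{Lemma~\ref{lem:stable}}
Write $K=\{x:\inp{w_i}{x}\le\theta_i\text{ for }i\le k\}$. Take $V$ from Lemma~\ref{lem:shape}, $\lambda$ from Lemma~\ref{lem:shrink}, and $t=\lambda^2/(100m)$. By the second item of Lemma~\ref{lem:shape}, every $x\in K[\lambda]$ satisfies
\[
\theta_i-\inp{w_i}{x}\ge\lambda\,(\theta_i-\inp{w_i}{a})\ge\tfrac\lambda2|\Pi w_i|\qquad\text{for all }i .
\]
Let $\mathcal E$ be the event that $|\inp{\Pi w_i}{x}|$ and $|\inp{\Pi w_i}{z}|$ are at most $2\sqrt m\,|\Pi w_i|$ for all $i$. It fails with probability at most $4ke^{-2m}$, which is at most $\gamma(K)/8$ because $e^m\ge e^L\ge32k$. On $\mathcal E$, definition (\ref{eq:noise}) gives
\[
|\inp{w_i}{x'-x}|\le(t+\sqrt{2t})\cdot2\sqrt m\,|\Pi w_i|\le5\sqrt{tm}\,|\Pi w_i|=\tfrac\lambda2|\Pi w_i| .
\]
So $x'\in K$ whenever $x\in K[\lambda]$ and $\mathcal E$ holds. Hence
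\[
\Pr[x\in K,\ x'\notin K]\le\gamma(K\setminus K[\lambda])+\Pr[\mathcal E\text{ fails}]\le\gamma(K)/4 .
\]
\end{proofof}

\section{Algorithm to learn combinations of polytopes}\label{sec:learn}

All our learning results follow from a single guarantee, stated in terms of the hinge loss. We write $u_+=\max\{u,0\}$.

\begin{definition}
Let $\mathcal F(k,b)$ be the set of finite sums $G=\sum_jc_j\one_{K_j}$, where each $K_j\subseteq\R^n$ is a $k$-facet polytope (possibly all of $\R^n$) and $\sum_j|c_j|\le b$.
\end{definition}

\begin{theorem}\label{thm:learn}
Let $k\ge3$, $b\ge1$ and $0<\eps\le1/2$. Given oracle access to any measurable $f:\R^n\to\{-1,1\}$, the algorithm \textsf{Learn-polytopes} runs in time $\poly(n)\cdot e^{O(\kappa(k,\eps/b))}$ and makes non-adaptive queries. With probability at least $0.9$ it outputs a hypothesis $\hat f$ with
\[
\dist(f,\hat f)\le\tfrac12\inf_{G\in\mathcal F(k,b)}\E(1-fG)_++3\eps .
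\]
The hypothesis can be evaluated within the same time bound, without access to $f$.
\end{theorem}

The theorems in the introduction are special cases, after rescaling $\eps$. If $G$ takes values in $\{-1,1\}$, then $\frac12\E(1-fG)_+=\dist(f,G)$. The classifier $2\cdot\one_K-1$ of a polytope lies in $\mathcal F(k,3)$, and a polyhedral classifier of size $k$ lies in $\mathcal F(k,k)$. This gives the agnostic results. If $f$ is the union of $K_1,\dots,K_k$, take $G=2\sum_j\one_{K_j}-1\in\mathcal F(k,2k+1)$. If $f$ is the majority of trees $g_1,\dots,g_k$, with ties resolved as $+1$, take $G=2\sum_jg_j+1\in\mathcal F(k,2k^2+1)$. In both cases $fG\ge1$ everywhere, so the infimum is zero.

The algorithm is shown in Figure~\ref{fig:learn}. It calls a routine \textsf{Find-correlation}, which does not try to find a correlated frequency. It returns some other function with a comparable correlation.

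\begin{lemma}\label{lem:find}
Let $0<\eta,\delta<1\le M$. Given oracle access to $h:\R^n\to[-1,1]$, the routine \textsf{Find-correlation} runs in time $\poly(n,M,1/\eta,1/\delta)$ and makes non-adaptive queries. It outputs a function $u$ with $\|u\|_2\le1$ that can be evaluated within the same time bound. If $|\E[h(x)e^{i\inp\xi x}]|\ge\eta$ for some $|\xi|\le M$, then $|\inp hu|\ge\eta/(4n)$ with probability at least $1-\delta$.
\end{lemma}

\begin{figure}[tb]
\begin{framed}\small
\noindent\underline{\textsf{Inputs}}\quad number of facets $k$, weight bound $b$, error parameter $\eps$.

\medskip\noindent\underline{\textsf{Parameters}}\quad $M=b\,e^{C\kappa(k,\eps/b)}$,\quad $\eta=\eps/M$,\quad $\alpha=\eta/(4n)$,\quad $T=\lceil8/(\eps\alpha^2)\rceil+1$.

\noindent The loss $\psi$ is given by $\psi(0)=0$ and $\psi'(u)=\min\{1,u_+/\eps\}$.

\medskip\noindent\underline{\textsf{Learning algorithm}}
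\begin{enumerate}
\item Set $H=0$. Repeat Steps 2--4 at most $T$ times.
\item Let $h=f\cdot\psi'(1-fH)$. Run \textsf{Find-correlation} on $h$ with $\eta$, $M$ and $\delta=1/(100T)$, obtaining $u_0$.
\item For each $u\in\{u_0,-u_0,-H\}$, estimate $\inp hu$ to within $\alpha/4$, with confidence $1-\delta$.
\item If the estimate for some $u$ is at least $3\alpha/4$, replace $H$ by $H+\eps\alpha u/2$, clipped to $[-1,1]$. Otherwise go to Step 5.
\item Query $C/\eps^2$ Gaussian points. Output the function $\sgn(H-\vartheta)$, $\vartheta\in[-1,1]$, that errs on the fewest.
\end{enumerate}
\end{framed}
\caption{The algorithm \textsf{Learn-polytopes}}\label{fig:learn}
\end{figure}

\begin{proofof}{Theorem~\ref{thm:learn}}
The function $H$ is evaluated by replaying its updates, and one query to $h$ costs one query to $f$. Step 3 averages variables with second moment at most $1$, so Chebyshev's inequality bounds the number of samples it needs. All query points can be drawn in advance. The running time is $\poly(n,M,1/\eps)$, which is of the stated form because $\kappa(k,\eps/b)\ge\ln(b/\eps)$.

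With probability at least $0.96$, every estimate in Step 3 is accurate and every call in Step 2 succeeds whenever a correlated frequency exists. Assume that this happens, and let $G\in\mathcal F(k,b)$. Apply Theorem~\ref{thm:structure}, with error $\eps/b$, to each polytope in $G$. This gives a cosine sum $g$ with $\|G-g\|_1\le\eps$ whose weight and frequencies are at most $M$.

Put $\mathcal L(H)=\E\psi(1-fH)$. The function $\psi$ is convex, its derivative is $(1/\eps)$-Lipschitz, and $u_+-\eps/2\le\psi(u)\le u_+$. Hence, with $h$ as in Step 2, every $w\in L_2$ satisfies
\begin{equation}\label{eq:smooth}
\mathcal L(H)-\inp hw\le\mathcal L(H+w)\le\mathcal L(H)-\inp hw+\|w\|_2^2/(2\eps).
\end{equation}
An update uses a function $u$ with $\|u\|_2\le1$ and $\inp hu\ge\alpha/2$, and clipping does not increase $\mathcal L$. By (\ref{eq:smooth}), each update lowers $\mathcal L$ by at least $\eps\alpha^2/8$. Since $\mathcal L\ge0$ and $\mathcal L(0)\le1$, the loop ends at a round in which no estimate reaches $3\alpha/4$.

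We claim that $\mathcal L(H)\le\mathcal L(g)+2\eps$ at that round. If not, (\ref{eq:smooth}) with $w=g-H$ shows that $\inp h{-H}>\eps$ or $\inp hg>\eps$. In the second case some frequency $\xi$ of $g$ has $|\E[he^{i\inp\xi x}]|\ge\eta$, and so $|\inp h{u_0}|\ge\alpha$. In either case one of the three candidates has correlation at least $\alpha$ with $h$. Its estimate is then at least $3\alpha/4$, a contradiction.

As $|H|\le1$, it follows that
\[
\E(1-fH)\le\mathcal L(H)+\eps/2\le\E(1-fg)_++\tfrac52\eps\le\E(1-fG)_++\tfrac72\eps .
\]
For $\vartheta$ uniform in $[-1,1]$, the expected error of $\sgn(H-\vartheta)$ is $\frac12\E(1-fH)$. Thresholds of $H$ form a class of VC dimension at most one, so with probability $0.99$ Step 5 finds a threshold whose error is within $\eps$ of the best.
\end{proofof}

\subsection{Finding a correlated function}

A plane wave is a product of functions of the single coordinates. The routine in Figure~\ref{fig:find} passes through the coordinates in order. After $j$ steps it holds a small space $E_j$ of functions of $x_1,\dots,x_j$, which retains everything about those coordinates that matters for the correlation of $h$ with a product.

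\begin{figure}[tb]
\begin{framed}\small
\noindent\underline{\textsf{Inputs}}\quad oracle $h$, correlation $\eta$, frequency bound $M$, confidence parameter $\delta$.

\medskip\noindent\underline{\textsf{Parameters}}\quad $\tau=(\eta/(4n))^2$,\quad $q=\lceil C(M/\eta)^4\rceil$.

\noindent $I_1,\dots,I_q$ are intervals of Gaussian measure $1/q$ that partition $\R$.

\medskip\noindent\underline{\textsf{Algorithm}}
\begin{enumerate}
\item Let $E_0$ be the space of constants, with basis $\{1\}$. Perform Steps 2--4 for $j=1,\dots,n$.
\item Let $(e_a)$ list the functions $e(x_1,\dots,x_{j-1})\cdot\sqrt q\,\one_{I_l}(x_j)$, for $e$ in the basis of $E_{j-1}$ and $l\le q$.
\item By sampling, compute a symmetric matrix $\widehat A$ within $\tau$, in operator norm, of
\[
A_{a,a'}=\E\big[h(y,z)\,h(y',z)\,e_a(y)\,e_{a'}(y')\big],
\]
where $y,y'\in\R^j$ and $z\in\R^{n-j}$ are independent Gaussian vectors.
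\item Take orthonormal eigenvectors of $\widehat A$ for the eigenvalues above $2\tau$. The corresponding combinations of the $e_a$ form the basis of $E_j$. If there are none, or more than $1/\tau$, output $0$.
\item Output any basis element of $E_n$.
\end{enumerate}
\end{framed}
\caption{The routine \textsf{Find-correlation}}\label{fig:find}
\end{figure}

\begin{proofof}{Lemma~\ref{lem:find}}
By induction the functions $e_a$ are orthonormal, and there are at most $q/\tau$ of them. The values of the basis of $E_j$ at a point are obtained from those of $E_{j-1}$ by one matrix multiplication. Each variable averaged in Step 3 has second moment at most $1$. So polynomially many samples make all $n$ estimates accurate with probability $1-\delta$. Assume that they are accurate.

For $e=\sum_a\beta_ae_a$, with real or complex coefficients, we have
\begin{equation}\label{eq:form}
\beta^*A\beta=\E_z\big|\E_y[h(y,z)e(y)]\big|^2 .
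\end{equation}
Thus $A$ is positive semidefinite, and Bessel's inequality gives $\operatorname{tr}A\le\|h\|_2^2\le1$. The form (\ref{eq:form}) is at least $\tau\|e\|_2^2$ on $E_j$, so $\dim E_j\le1/\tau$. It is at most $3\tau\|e\|_2^2$ on the orthogonal complement of $E_j$ in the span of the $e_a$.

Now let $\xi$ be as in the statement. Let $[x_j]$ be the conditional mean of $x_j$ given the interval that contains it. The two unbounded intervals have conditional variance at most $1$, and the other intervals have total length $O(\sqrt{\ln q})$. Hence $\E(x_j-[x_j])^2=O((\ln q)/q)\le(\eta/(2M))^2$. Put $\phi_j=e^{i\xi_j[x_j]}$ and $\phi=\phi_1\cdots\phi_n$. The rounding errors are independent and have mean zero, so $\|\phi-e^{i\inp\xi x}\|_2\le\eta/2$. Therefore $|\E[h\phi]|\ge\eta/2$.

Let $\chi_0=1$, and let $\chi_j$ be the orthogonal projection of $\chi_{j-1}\phi_j$ onto the complex span of $E_j$. (If some $E_j$ is zero, take all later ones to be zero.) The difference $\chi_{j-1}\phi_j-\chi_j$ lies in the span of the $e_a$, is orthogonal to $E_j$, and has norm at most $1$. Also
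\[
\phi-\chi_n=\sum_{j=1}^n(\chi_{j-1}\phi_j-\chi_j)\,\phi_{j+1}\cdots\phi_n .
\]
By (\ref{eq:form}) and Cauchy--Schwarz, each summand has correlation at most $\sqrt{3\tau}$ with $h$. Since $n\sqrt{3\tau}<\eta/2$, we conclude that $\chi_n\ne0$, and so $E_n\neq\{0\}$. For $j=n$ the form (\ref{eq:form}) equals $|\inp he|^2$. Hence every basis element $u$ of $E_n$ has $|\inp hu|\ge\sqrt\tau=\eta/(4n)$.
\end{proofof}

\section{A lower bound on the weight}\label{sec:lb}

We now show that the size in Theorem~\ref{thm:structure} cannot be made polynomial in $k/\eps$. The argument takes a product of independent copies of one hard example, in the spirit of the lower bounds for DNFs in~\cite{DETT10,Ghe26}.

\begin{theorem}\label{thm:lb}
For every sufficiently large $N$ and every $r\ge1$ there is a cube $K\subseteq\R^{Nr}$ such that every cosine sum $g$ with $\|\one_K-g\|_1\le5^{-r}/2$ has weight at least $N^{r/2}/2$.
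\end{theorem}

The cube has $2Nr$ facets. Taking $r=\lfloor\log_5(k/2)\rfloor$ and $N=\lfloor k/(2r)\rfloor$ gives the statement in the introduction.

\begin{proof}
Choose $\theta$ with $\Pr[|x_1|>\theta]=1/N$. Let $Q=[-\theta,\theta]^N$, $p=\gamma(Q)=(1-1/N)^N$ and $u=\one_Q-p$. Then $|u|\le1$ and $\inp u{\one_Q}=p(1-p)\ge1/5$. We first show that $u$ is almost uncorrelated with every plane wave.

Let $\varphi(\xi)=e^{-\xi^2/2}$. Let $\varphi_{\rm in}$ and $\varphi_{\rm out}$ be the characteristic functions of $x_1$ conditioned on $|x_1|\le\theta$ and on $|x_1|>\theta$, and put $\omega(\xi)=\min\{1,\xi^2\}$. Both conditional laws are symmetric and have second moment $O(\ln N)$, so
\[
|\varphi-\varphi_{\rm in}|=\frac{|\varphi_{\rm out}-\varphi_{\rm in}|}{N}\le\frac{C\ln N}{N}\,\omega .
\]
Since $\varphi\le1-\omega/3$, both $\varphi$ and $|\varphi_{\rm in}|$ are at most $e^{-\omega/4}$ when $N$ is large. For $\xi\in\R^N$ let $\Omega=\sum_j\omega(\xi_j)$. Exchanging the factors one at a time gives
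\[
\big|\E[ue^{i\inp\xi x}]\big|=p\,\Big|\prod_j\varphi_{\rm in}(\xi_j)-\prod_j\varphi(\xi_j)\Big|\le\frac{C\ln N}{N}\,\Omega\,e^{-(\Omega-1)/4}\le\frac{1}{5\sqrt N}
\]
for large $N$.

Let $K=Q^r$, and let $U$ be the product of $r$ copies of $u$ on disjoint blocks of variables. If $g$ has weight $W$, then
\[
5^{-r}\le\inp U{\one_K}\le\|\one_K-g\|_1+\inp Ug\le\tfrac12\,5^{-r}+W\,5^{-r}N^{-r/2}.\qedhere
\]
\end{proof}

\appendix

\section{From linear juntas to cosines}

The conversion uses Fourier inversion, followed by Maurey's sampling argument as in Barron~\cite{Bar93}.

\begin{lemma}\label{lem:cosine}
Let $K$ be a $k$-facet polytope, where $k\ge3$. Let $J,W\ge1$ and $0<\eps\le1/2$. If $\one_K$ is within $\eps$ of a $(J,W)$-sum in $L_1$, then it is within $5\eps$ of a cosine sum of size
\[
\exp\Big(O\big(\ln(W/\eps)+J\ln((\ln k)/\eps)\big)\Big).
\]
\end{lemma}

\begin{proof}
Write the terms of the sum as $u_j(A_jx)$, where $A_j$ has $J_j\le J$ orthonormal rows. Let $R^2=2J+8\ln(W/\eps)$ and $\tilde u_j=u_j\one_{R\B}$. A Gaussian vector in $\R^{J_j}$ lies outside $R\B$ with probability at most $2^{J/2}e^{-R^2/4}\le(\eps/W)^2$. By Cauchy--Schwarz, replacing every $u_j$ by $\tilde u_j$ costs at most $\eps$ in total.

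By Fact~\ref{fact:nazarov} we can choose $t$ so that $\|\one_K-P_t\one_K\|_1\le\eps$ and $\sigma=\sqrt{1-e^{-2t}}$ is at least $c\eps/\sqrt{\ln k}$. Then $\one_K$ is within $3\eps$ of
\[
g(x)=\sum_j(P_t\tilde u_j)(A_jx).
\]
The Lebesgue integral of $|\tilde u_j|$ is at most $(2\pi)^{J_j/2}e^{R^2/2}\|u_j\|_2$, and this bounds its Fourier transform $\mathcal F\tilde u_j$. By Fourier inversion,
\[
P_t\tilde u_j(y)=(2\pi)^{-J_j}\int\mathcal F\tilde u_j(\zeta)\,e^{-\sigma^2|\zeta|^2/2}\,e^{ie^{-t}\inp\zeta y}\,d\zeta .
\]
The coefficient of the plane wave is at most $\sigma^{-J}e^{R^2/2}\|u_j\|_2$ times the density of $N(0,\sigma^{-2}I)$ at $\zeta$. Hence $g(x)=\int e^{i\inp\xi x}d\nu(\xi)$ for a complex measure $\nu$ on $\R^n$ with
\[
|\nu|(\R^n)\le W':=W\sigma^{-J}e^{R^2/2},\qquad\int|\xi|\,d|\nu|\le W'\sqrt J/\sigma .
\]
Deleting the frequencies with $|\xi|>W'\sqrt J/(\sigma\eps)$ changes $g$ by at most $\eps$ at every point. The real part of what remains is an average of cosines of amplitude at most $W'$. The empirical mean of $\lceil(W'/\eps)^2\rceil$ independent samples from this average has expected squared $L_2$ error at most $\eps^2$. So some such mean is within $5\eps$ of $\one_K$, and its size is as claimed.
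\end{proof}

\section{A better bound for constant error}

When $\eps$ is not small, it is better to truncate the Hermite expansion of a smooth approximation to the polytope. The derivative estimate below is of the type introduced by Bentkus~\cite{Ben90}, and it plays the role of the bound on Fourier coefficients in~\cite{Man95}.

\begin{proposition}\label{prop:constant}
Let $K$ be a $k$-facet polytope, where $k\ge3$, and let $0<\eps\le1/2$. Then $\one_K$ is within $\eps$ in $L_2$ of a $(J,W)$-sum with $J=O(\eps^{-4}\ln k)$ and $W=((\ln k)/\eps)^{O(J)}$.
\end{proposition}

\begin{proof}
We use the notation of Fact~\ref{fact:nazarov}. Put $u=\eps^2/(16s)$ and $\beta=\ln(4k/\eps)/u$. For $y\in\R^k$ let
\[
Z(y)=\sum_ie^{\beta(y_i-\theta_i)},\qquad\Psi(y)=e^{-Z(y)},\qquad g(x)=\Psi(\inp{w_1}{x},\dots,\inp{w_k}{x}).
\]
Where $|\Phi(x)|>u$ we have $|g-\one_K|\le ke^{-\beta u}=\eps/4$, and the remaining set has measure at most $\eps^2/8$. So $\|g-\one_K\|_2\le\eps/2$. By Fact~\ref{fact:nazarov} again,
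\[
(1-e^{-1})\,\|\one_K^{>J}\|_2^2\le\inp{\one_K}{\one_K-P_{1/J}\one_K}\le Cs/\sqrt J .
\]
Thus $\|\one_K^{>J}\|_2\le\eps/2$ for some $J=O(s^2/\eps^4)$, and then $\|\one_K-g^{\le J}\|_2\le\eps$.

Gaussian integration by parts gives
\[
g^{=d}=\frac1{d!}\sum_{i_1,\dots,i_d}\E[\partial_{i_1}\cdots\partial_{i_d}\Psi]\cdot\big(\inp{w_{i_1}}{x}\cdots\inp{w_{i_d}}{x}\big)^{=d},
\]
where the derivatives are evaluated at $(\inp{w_i}{x})_i$. The last factor is a linear $d$-junta of $L_2$ norm at most $\sqrt{d!}$. Let $\mathsf S(d,j)$ be the number of partitions of $d$ items into $j$ blocks. Mixed partial derivatives of $Z$ vanish, so for $d\ge1$ the chain rule gives
\[
\sum_{i_1,\dots,i_d}|\partial_{i_1}\cdots\partial_{i_d}\Psi|\le\beta^d\sum_{j}\mathsf S(d,j)\,Z^je^{-Z}\le\beta^d\sum_j\mathsf S(d,j)\,j!\le(\beta d)^d .
\]
The last step holds because $\mathsf S(d,j)\,j!$ counts the maps from $\{1,\dots,d\}$ to itself with image $\{1,\dots,j\}$. Hence $g^{\le J}$ is a $(J,W)$-sum with $W=(J+1)(\beta J)^J$. Both $\beta$ and $J$ are polynomial in $(\ln k)/\eps$.
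\end{proof}

\end{document}
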